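\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,amsthm,a4wide}
\numberwithin{equation}{section}

\newcommand{\co}{\mathbb{C}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rea}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}
\sloppy
\title[Hyperinvariant subspaces for nuclear perturbations]
{Hyperinvariant subspaces for nuclear perturbations of scalar type operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a trace class perturbation of a normal operator is either a
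multiple of the identity or has a nontrivial hyperinvariant subspace. This
answers a question of Foia\c{s}, Jung, Ko and Pearcy on rank one perturbations
of diagonal operators. The same conclusion holds for nuclear perturbations of
multiplication operators in $L^p$, $1<p<\infty$, and for finite rank
perturbations of scalar type spectral operators in an arbitrary complex Banach
space. In all these cases we show more: every disc centered at a point of the
essential spectrum carries a nonzero local spectral subspace of the operator
and one of its adjoint. The proof rests on an alternative for the set where the
generating function of the perturbation is small.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Perturbations of normal and scalar type operators}

Let $T$ be a bounded operator in a complex Banach space $X$. A closed subspace
of $X$ is \emph{hyperinvariant} for $T$ if it is invariant under every bounded
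operator which commutes with $T$. It is \emph{nontrivial} if it is different
from $\{0\}$ and $X$. Recent preprints give operators without such subspaces in
Hilbert space \cite{oai}, and even operators without nontrivial invariant
subspaces in the reflexive spaces $L^p$ \cite{lp}. Thus, positive results must
use some structure of $T$.

The best structure one can ask for is a spectral resolution. An operator $S$ is
of \emph{scalar type} if $S=\int z\,dP(z)$, where $P$ is a strongly countably
additive projection-valued measure on $\sigma(S)$; see \cite[Chapter XV]{ds}.
Examples are normal operators, multiplication operators in $L^p(\mu)$,
$1\le p<\infty$, and bounded diagonal operators with respect to an
unconditional basis. The projections $P(\Delta)$ provide many hyperinvariant
subspaces, but they may be destroyed by a perturbation of rank one.

Pearcy \cite[Problem K]{pe} asked whether every rank one perturbation
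$T=N+u\otimes v$ of a diagonal normal operator has a nontrivial invariant
subspace. Foia\c{s}, Jung, Ko and Pearcy \cite{fjkp} (see also \cite{jung})
asked whether such an operator, unless it is a multiple of the identity, has a
nontrivial \emph{hyperinvariant} subspace. This second problem is our subject.
The earlier results fall into three groups.
\begin{itemize}
\item \emph{Thin spectrum.} If the spectrum of a normal operator lies on a
smooth curve, then any Schatten class perturbation can be treated by means of
resolvent estimates \cite{rr}. Compact perturbations of scalar type operators
were studied, under additional assumptions, by Albrecht and Chevreau \cite{ac}.

\item \emph{Small perturbations.} Let $\alpha_n$ and $\beta_n$ be the
coordinates of $u$ and $v$ in the eigenbasis of $N$. Hyperinvariant subspaces
were found for coordinates in $\ell^{2/3}$ in \cite{fjkp}, and for coordinates
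in $\ell^1$ by Fang and Xia \cite{fx}. Gallardo-Guti\'errez and
Gonz\'alez-Do\~na \cite{gg1} reached the condition
$$
\sum_n\Big(|\alpha_n|^2\log\frac1{|\alpha_n|}+
|\beta_n|^2\log\frac1{|\beta_n|}\Big)<\infty .
$$
For some perturbations of infinite rank see \cite{kl,gg2}. Putinar and
Yakubovich \cite{py} treated finite rank perturbations of nondiagonal normal
operators under geometric conditions on the spectral measure.

\item \emph{Invariant subspaces.} Very recently, Guo, Jiang, Wang and Zhu
\cite{gjwz} solved Pearcy's problem. They proved that every trace class
perturbation of a subnormal operator in a Hilbert space has a nontrivial
invariant subspace.
\end{itemize}

\subsection{Existence of hyperinvariant subspaces}

For $u\in X$ and $v\in X^*$ put $(u\otimes v)x=\langle x,v\rangle u$. An
operator $V$ is \emph{$s$-nuclear}, $0<s\le1$, if it has a representation
$$
V=\sum_{k\ge1}u_k\otimes v_k,\qquad \sum_k(\|u_k\|\,\|v_k\|)^s<\infty .
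$$
For $s=1$ these are the \emph{nuclear} operators, which in a Hilbert space form
the trace class.

\begin{theorem}\label{main}
Let $T=S+V$ be an operator in $X$, and assume that one of the following holds:
\smallskip

{\rm (i)} $X$ is an arbitrary complex Banach space, $S$ is of scalar type, and
$V$ is $1/2$-nuclear \textup(for instance, of finite rank\textup);
\smallskip

{\rm (ii)} $X=L^p(\mu)$, $1<p<\infty$, $S$ is the operator of multiplication by
a bounded measurable function, and $V$ is nuclear.
\smallskip

\noindent Then either $T$ is a multiple of the identity, or $T$ has a
nontrivial hyperinvariant subspace.
\end{theorem}

By the spectral theorem, normal operators are covered by (ii) with $p=2$. We
obtain a positive answer to the question of \cite{fjkp}, with no restriction on
the spectrum, the spectral measure or the multiplicity.

\begin{corollary}\label{hilb}
Let $N$ be a normal operator and let $V$ be of trace class. If $N+V$ is not a
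multiple of the identity, then it has a nontrivial hyperinvariant subspace. In
particular, all operators commuting with $N+V$ have a common nontrivial
invariant subspace.
\end{corollary}

The existence of an \emph{invariant} subspace for $N+V$ is due to \cite{gjwz};
our proof does not use that paper. The contribution of Corollary \ref{hilb} is
hyperinvariance. Outside Hilbert spaces, to the best of our knowledge, Theorem
\ref{main} is new even for invariant subspaces, and even for rank one
perturbations of diagonal operators in $\ell^p$ or $c_0$.

\subsection{Localization of the spectrum}

For a compact set $F\subset\co$ denote by $X_T(F)$ the \emph{local spectral
subspace} of $T$. It consists of the vectors $x$ for which there is a
holomorphic function $x(\cdot):\co\setminus F\to X$ such that
$$
(T-w)x(w)=x,\qquad w\in\co\setminus F .
$$
The essential spectrum $\sigma_e(S)$ of a scalar type operator is the set of
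points $a$ such that $P(D)$ has infinite rank for every disc $D$ centered at
$a$. Theorem \ref{main} is a consequence of the following result.

\begin{theorem}\label{loc}
Let $T=S+V$ satisfy {\rm (i)} or {\rm (ii)}. Then for every open disc $D$
centered at a point of $\sigma_e(S)$ we have
$$
X_T(\overline D)\ne\{0\}\qquad\text{and}\qquad X^*_{T^*}(\overline D)\ne\{0\}.
$$
\end{theorem}

\subsection{Generating functions and Cauchy transforms}

Our starting point is the approach of Baranov, Belov and Borichev \cite{bbb} to
spectral synthesis. Through the model of Baranov and Yakubovich \cite{by}, it
applies to rank one perturbations of compact selfadjoint operators. In
\cite[Sections 3 and 4]{bbb} one partitions the zeros of a generating function
$G$ and looks for two vectors whose Cauchy transforms are divisible by the two
corresponding factors of $G$. The vectors are then built by prescribing their
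Cauchy transforms.

The same equation governs our problem. Let $T=S+u\otimes v$,
$R(z)=(S-z)^{-1}$, and $G(z)=1+\langle R(z)u,v\rangle$. By the resolvent
formula, a functional $y$ annihilates the orbit of a vector $x$ if and only if,
near infinity,
\begin{equation}\label{prod}
\langle R(z)x,v\rangle\,\langle R(z)u,y\rangle=G(z)\,\langle R(z)x,y\rangle .
\end{equation}
This identity between four Cauchy transforms is the analogue of the product
identity of \cite[Section 4]{bbb}. However, $G$ is now the Cauchy transform of
a general planar measure. It need not be meromorphic or continuous, and it has
no canonical factorization.

We replace the partition of the zeros by a Lipschitz cut-off function which is
locally constant on the set where $G$ is small. If there is no such function,
then some curve of a fixed size lies almost entirely in this set. The points of
the curve are approximate eigenvalues. The corresponding approximate
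eigenvectors may have huge norms, but a suitable average of them is bounded and
has a nonzero weak limit.

Several other ingredients are borrowed. The alternative between a barrier and
an escaping curve is in the spirit of Thomson's work on bounded point
evaluations \cite{th}. The $\dbar$-formula in Section \ref{case1} is a version
of Dyn'kin's calculus \cite{dy}. Matrix generating functions appear in
\cite{py}, and the factorization of a trace class perturbation into two
Hilbert--Schmidt operators is also used in \cite{gjwz}. The averaging depends
on Tolsa's theorem on analytic capacity \cite{to1} and on a duality argument of
Davie and {\O}ksendal \cite{do}.
\medskip

{\bf Organization of the paper.} Section \ref{prel} collects the auxiliary
results. In Section \ref{plan} we pass to rational generating functions and
divide the proof of Theorem \ref{loc} into two cases. They are treated in
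Sections \ref{case1} and \ref{case2}. Theorem \ref{main} is deduced in Section
\ref{final}.
\smallskip

{\bf Notations.} All pairings are bilinear, and ${}^*$ denotes the Banach space
adjoint. We write $D(a,r)$ for an open disc, $m$ for the area measure, and $q'$
for the exponent conjugate to $q$. The projection of $\ell^q$ or $\ell^{q'}$
onto the first $L$ coordinates is denoted by $Q_L$. We fix a constant $K$ such
that $\|\int g\,dP\|\le K\sup|g|$ for all bounded Borel functions $g$.

\section{Preliminaries on spectral measures and Cauchy transforms}\label{prel}

\subsection{Factorization of the perturbation}

For $1<q<\infty$ let $\M=\ell^q(\ell^{q'})$ be the space of matrices
$g=(g_{kl})$ with the norm
$$
\|g\|_\M=\Big(\sum_k\Big(\sum_l|g_{kl}|^{q'}\Big)^{q/q'}\Big)^{1/q}.
$$
By H\"older's inequality, this norm dominates the operator norm in $\ell^q$. It
does not increase when rows or columns are deleted. Assumptions (i) and (ii)
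enter the proof of Theorem \ref{loc} only through the next lemma.

\begin{lemma}\label{fact}
Assume {\rm (i)} or {\rm (ii)}. There exist $q\in(1,\infty)$, bounded operators
$A:\ell^q\to X$ and $B:X\to\ell^q$ with $V=AB$, a weakly compact set
$\W\subset X$, a bounded set $\W_*\subset X^*$, and numbers $\vep_L\to0$ such
that
$$
\|A(I-Q_L)\|+\|(I-Q_L)B\|\le\vep_L,
$$
and the following holds for every finite Borel partition $\{\Delta_i\}$ of
$\sigma(S)$, with $P_i=P(\Delta_i)$\textup:
\smallskip

{\rm (a)} if $\|\varphi_i\|_{q}\le1$ and $\|\psi_i\|_{q'}\le1$ for all $i$, then
$$
\sum_iP_iA\varphi_i\in\W,\qquad \sum_iP_i^*B^*\psi_i\in\W_*;
$$

{\rm (b)} $\displaystyle\sum_i\big(\|(I-Q_L)BP_iA\|_\M+\|BP_iA(I-Q_L)\|_\M\big)
\le\vep_L$.
\end{lemma}

\begin{proof}
In both cases we put $Ae=\sum_le_lu_l$ and $Bx=(\langle x,v_k\rangle)_k$, after
a suitable normalization. The matrix of $BP_iA$ is
$(\langle P_iu_l,v_k\rangle)_{k,l}$.

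(i) We may assume that $\|u_k\|=\|v_k\|=t_k$ and $\sum t_k<\infty$. Take $q=2$.
The norms of $A(I-Q_L)$ and $(I-Q_L)B$ are at most $\sum_{k>L}t_k$. The first
sum in (a) has the form $\sum_l(\int g_l\,dP)u_l$ with $|g_l|\le1$. The range of
a countably additive vector measure is relatively weakly compact
\cite[Corollary I.2.7]{du}. By Krein's theorem on convex hulls, so is the set
$\{(\int g\,dP)u_l:|g|\le1\}$ for each $l$. This set lies in the ball of radius
$Kt_l$. Hence the set of all sums $\sum_l(\int g_l\,dP)u_l$ is contained in an
arbitrarily small neighborhood of a weakly compact set. It is therefore
relatively weakly compact, and we take its weak closure as $\W$. The second sum
in (a) has norm at most $K\sum t_k$. Finally,
$\sum_i|\langle P_iu_l,v_k\rangle|\le Kt_kt_l$ and
$\|g\|_\M\le\sum_{k,l}|g_{kl}|$, which gives (b).

(ii) We may assume that $\|u_k\|_p^p=\|v_k\|_{p'}^{p'}=t_k$ and
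$\sum t_k<\infty$. Take $q=p'$ and consider the functions
$$
\alpha_L=\Big(\sum_{l>L}|u_l|^p\Big)^{1/p},\qquad
\beta_L=\Big(\sum_{k>L}|v_k|^{p'}\Big)^{1/p'},\qquad L\ge0 .
$$
Their norms in $L^p$ and $L^{p'}$, respectively, are finite and tend to zero.
Pointwise almost everywhere,
$$
|A(I-Q_L)\varphi|\le\alpha_L\|\varphi\|_q,\qquad
|B^*(I-Q_L)\psi|\le\beta_L\|\psi\|_{q'} .
$$
This gives the estimate for $A(I-Q_L)$ and $(I-Q_L)B$. The $P_i$ are
multiplications by the indicators of disjoint sets. Hence the sums in (a) are
dominated by $\alpha_0$ and $\beta_0$, and we can take closed balls as $\W$ and
$\W_*$. The $\M$-norm of the matrix $(v_k(t)u_l(t))_{k>L,\,l\ge1}$ equals
$\beta_L(t)\alpha_0(t)$, and similarly for the columns. So the sum in (b) is at
most $\int(\beta_L\alpha_0+\beta_0\alpha_L)\,d\mu$, which tends to zero.
\end{proof}

\subsection{Measures on curves}

For a positive measure $\eta$ on $\co$ consider the truncated Cauchy operators
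$$
\CC_{\eta,\vep}f(z)=\int_{|\zeta-z|>\vep}\frac{f(\zeta)\,d\eta(\zeta)}{\zeta-z}.
$$
If they are uniformly bounded in $L^2(\eta)$, we denote by $\CC_\eta$ any of
their weak limit points as $\vep\to0$. Outside the support of $f$, the function
$\CC_\eta f$ is given by the usual Cauchy integral. We use two known results.

\begin{thmA}
There is an absolute constant $c>0$ such that every nondegenerate continuum
$\Gamma\subset\co$ carries a positive measure $\eta$ satisfying
$\eta(\Gamma)\ge c\diam\Gamma$,
\begin{equation}\label{growth}
\eta\big(\overline{D(z,\rho)}\big)\le\rho,\qquad z\in\co,\ \rho>0,
\end{equation}
and $\|\CC_{\eta,\vep}\|_{L^2(\eta)\to L^2(\eta)}\le1$ for all $\vep>0$.
\end{thmA}

Indeed, the analytic capacity of a continuum is at least one quarter of its
diameter. By Tolsa's theorem \cite{to1}, the analytic capacity of a compact set
is comparable to the supremum of the masses of such measures on it; see
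\cite[Theorems 4.14 and 6.1]{to2}.

The second result is the vector-valued form of the nonhomogeneous
Calder\'on--Zygmund theory of Nazarov, Treil and Volberg \cite{ntv} and Tolsa.
It is due to Garc\'{\i}a-Cuerva and Martell \cite{gm}.

\begin{thmB}
Let $\eta(D(z,\rho))\le2\rho$ for all discs, let $Y$ be a Banach space, and let
$1<s<\infty$. If $\CC_\eta$ is bounded in $L^2(\eta;Y)$, then it is bounded in
$L^2(\eta;\ell^s(Y))$ and from $L^1(\eta;\ell^s(Y))$ to
$L^{1,\infty}(\eta;\ell^s(Y))$. The bounds depend only on $s$ and on the norm
of $\CC_\eta$ in $L^2(\eta;Y)$.
\end{thmB}

\begin{lemma}\label{curve}
Every continuum $\Gamma$ with $\diam\Gamma\ge r>0$ carries a positive measure
$\eta$ of mass $cr$ which satisfies \eqref{growth} and has the following
property. Let $Y$ be one of the spaces $\M$, $\ell^q$, $\ell^{q'}$. Then for
every finite set $\Lambda\subset\co$ and all $g_\zeta\in Y$,
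\begin{equation}\label{weak}
\eta\Big\{z:\Big\|\sum_{\zeta\in\Lambda}\frac{g_\zeta}{\zeta-z}\Big\|_Y>t\Big\}
\le\frac{C_q}{t}\sum_{\zeta\in\Lambda}\|g_\zeta\|_Y,\qquad t>0,
\end{equation}
where $C_q$ depends only on $q$.
\end{lemma}

\begin{proof}
Take the measure from Theorem A and multiply it by a constant not exceeding
$1$ so that its mass becomes $cr$. Since $\ell^q$ and $\ell^{q'}$ embed
isometrically in $\M$, it suffices to consider $Y=\M$.

Let $\rho>0$ be so small that the discs $D(\zeta,\rho)$, $\zeta\in\Lambda$, are
disjoint. Let $\eta_1$ be the restriction of $\eta$ to the complement of these
discs, and let $\eta_2$ be the restriction of $\tau m$ to
$\bigcup_\zeta D(\zeta,\rho/2)$, where $\tau>0$. As $\tau\to0$, the norms of
the truncated Cauchy operators in $L^2(\eta_2)$ tend to zero uniformly, by the
Schur test. The same is true for the operators between $L^2(\eta_1)$ and
$L^2(\eta_2)$, because their kernels are bounded by $2/\rho$. Thus, for small
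$\tau$, the measure $\tilde\eta=\eta_1+\eta_2$ satisfies the growth condition
of Theorem B, and the norm of $\CC_{\tilde\eta}$ in $L^2(\tilde\eta)$ is at
most $2$.

Apply Theorem B first with $Y=\co$, $s=q'$, and then with $Y=\ell^{q'}$, $s=q$.
We get the weak type $(1,1)$ estimate for $\M$-valued functions, with a
constant depending only on $q$. Consider the function which equals
$g_\zeta/\eta_2(D(\zeta,\rho/2))$ on each disc $D(\zeta,\rho/2)$ and vanishes
elsewhere. Its $L^1$-norm is $\sum\|g_\zeta\|_\M$. By the mean value theorem,
its Cauchy integral equals $\sum g_\zeta/(\zeta-z)$ on the support of $\eta_1$.
This proves \eqref{weak} for $\eta_1$. It remains to let $\rho\to0$ and to note
that $\eta$ has no atoms.
\end{proof}

\subsection{Local spectral subspaces}

The first lemma is standard; see \cite[Proposition 2.5.1]{ln}.

\begin{lemma}\label{orth}
Let $F_1$ and $F_2$ be disjoint compact sets. If $X_T(F_1)\ne\{0\}$ and
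$X^*_{T^*}(F_2)\ne\{0\}$, then $T$ has a nontrivial hyperinvariant subspace.
\end{lemma}

\begin{proof}
Take nonzero $x\in X_T(F_1)$ and $y\in X^*_{T^*}(F_2)$, and let $U$ commute
with $T$. For $w\notin F_1\cup F_2$,
$$
\langle Ux(w),y\rangle=\langle Ux(w),(T^*-w)y(w)\rangle=\langle Ux,y(w)\rangle .
$$
So the two sides define an entire function. At infinity it equals
$-\langle Ux,y\rangle w^{-1}+O(w^{-2})$, whence $\langle Ux,y\rangle=0$. The
closure of $\{Ux:UT=TU\}$ is a hyperinvariant subspace which contains $x$ and
is annihilated by $y$.
\end{proof}

\begin{lemma}\label{limit}
Let $F$ be compact and let $T_n\to T$ in norm. Let $x_n\in X$, and let
$x_n(\cdot):\co\setminus F\to X$ be holomorphic functions, uniformly bounded on
compact sets. Assume that
\smallskip

{\rm (a)} the sequences $\{x_n\}$ and $\{x_n(w)\}$, $w\notin F$, are relatively
weakly compact\textup;

{\rm (b)} $\|(T_n-w)x_n(w)-x_n\|\to0$ for every $w\notin F$\textup;

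{\rm (c)} $\liminf_n|\langle x_n,y\rangle|>0$ for some $y\in X^*$.
\smallskip

\noindent Then $X_T(F)\ne\{0\}$. The same is true for $T^*$ and sequences in
$X^*$, if in {\rm (a)} we require only boundedness and in {\rm (c)} we pair
with a vector from $X$.
\end{lemma}

\begin{proof}
Let $x$ and $x(w)$ be the weak limits of $x_n$ and $x_n(w)$ along a fixed free
ultrafilter. By Montel's theorem, $x(\cdot)$ is weakly holomorphic, hence
holomorphic. By (b) we have $(T-w)x(w)=x$, and by (c) we have $x\ne0$. In $X^*$
we use weak$^*$ limits, and recall that a locally bounded weak$^*$ holomorphic
function is holomorphic.
\end{proof}

\section{Plan of the proof of Theorem \ref{loc}}\label{plan}

From now on we fix a point $a\in\sigma_e(S)$, a disc $D=D(a,r)$, and the
objects given by Lemma \ref{fact}.

\subsection{Reduction to rational generating functions}

For each $j\ge1$ divide $\sigma(S)$ into finitely many nonempty Borel sets of
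diameter less than $1/j$, and choose a point in each of them. Let $\Lambda_j$
be the set of the chosen points. For $\zeta\in\Lambda_j$ let $P_\zeta$ be the
spectral projection of the piece containing $\zeta$. Put
$$
S_j=\sum_{\zeta\in\Lambda_j}\zeta P_\zeta,\qquad
R_j(z)=\sum_{\zeta\in\Lambda_j}\frac{P_\zeta}{\zeta-z},\qquad
T_j=S_j+AQ_jB .
$$
Then $T_j\to T$ in norm. Let $E_j=Q_j\ell^q$ and $E_j^*=Q_j\ell^{q'}$. The
\emph{generating function} of $T_j$ is the rational matrix function
\begin{equation}\label{gen}
G_j(z)=I+Q_jBR_j(z)A\big|_{E_j}
=I+\sum_{\zeta\in\Lambda_j}\frac{Q_jBP_\zeta AQ_j}{\zeta-z},
\end{equation}
acting in $E_j$. For $z\notin\Lambda_j$, $e\in E_j$ and $e^*\in E_j^*$ we have
\begin{equation}\label{eig}
(T_j-z)R_j(z)Ae=AG_j(z)e,\qquad
(T_j^*-z)R_j(z)^*B^*e^*=B^*G_j(z)^*e^* .
\end{equation}

We will construct our vectors by integrating $R_j(z)Ae$ with respect to $z$.
Let $t>0$. We say that an $E_j$-valued measure $\omega$ on $\overline D$ is
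\emph{$t$-bounded} if its total variation is at most $t$ and, for every
$\zeta\in\Lambda_j$, the integral
$$
\widehat\omega(\zeta)=\int\frac{d\omega(z)}{\zeta-z}
$$
converges absolutely and satisfies $\|\widehat\omega(\zeta)\|\le t$. For such
a measure put
$$
x[\omega]=\int R_j(z)A\,d\omega(z)
=\sum_{\zeta\in\Lambda_j}P_\zeta A\,\widehat\omega(\zeta),
\qquad d\omega_w(z)=\frac{d\omega(z)}{z-w},\quad w\notin\overline D .
$$
For $E_j^*$-valued measures we use the same terminology and put
$y[\omega]=\int R_j(z)^*B^*\,d\omega(z)$.

\begin{lemma}\label{vect}
Let $\omega$ be a $t$-bounded $E_j$-valued measure. Let $w\notin\overline D$
and $d=\dist(w,\overline D)$. Then
$$
x[\omega]\in t\W,\qquad x[\omega_w]\in 2t(d^{-1}+d^{-2})\W,
$$
the vector $x[\omega_w]$ depends holomorphically on $w$, and
\begin{equation}\label{res}
(T_j-w)x[\omega_w]=x[\omega]+A\int G_j(z)\,d\omega_w(z).
\end{equation}
For $E_j^*$-valued measures the same holds with $y[\cdot]$, $\W_*$, $T_j^*$,
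$B^*$, $G_j^*$ in place of $x[\cdot]$, $\W$, $T_j$, $A$, $G_j$.
\end{lemma}

\begin{proof}
The first inclusion is Lemma \ref{fact}(a). For the second one we estimate
$\widehat{\omega_w}(\zeta)$. If $|\zeta-w|<d/2$, then $|\zeta-z|\ge d/2$ on
$\overline D$, and so $\|\widehat{\omega_w}(\zeta)\|\le2t/d^2$. Otherwise,
$$
\|\widehat{\omega_w}(\zeta)\|=\frac1{|\zeta-w|}
\Big\|\widehat\omega(\zeta)+\int\frac{d\omega(z)}{z-w}\Big\|
\le\frac2d\Big(t+\frac td\Big).
$$
Holomorphy is clear. To get \eqref{res}, write $T_j-w=(T_j-z)+(z-w)$ under the
integral and use \eqref{eig}. The dual statement is proved in the same way.
\end{proof}

\subsection{Outline of the proof}

Consider the open sets of approximate zeros of $G_j$,
$$
\Omega_{j,n}=\Big\{z\notin\Lambda_j:\ \min_{e\in E_j,\,\|e\|=1}\|G_j(z)e\|<\frac1n\Big\},
\qquad n\ge1 .
$$
The minimum here equals $\|G_j(z)^{-1}\|^{-1}$ if $G_j(z)$ is invertible, and
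zero otherwise. Hence $G_j^*$ defines the same sets.

We measure distances without counting the length inside $\Omega_{j,n}$. Namely,
put
$$
\psi_{j,n}(z)=\inf_\Gamma\int_\Gamma\mathbf 1_{\co\setminus\Omega_{j,n}}\,ds,
\qquad \delta_{j,n}=\min_{z\in\partial D}\psi_{j,n}(z),
$$
where the infimum is taken over all polygonal paths from $a$ to $z$. The
function $\psi_{j,n}$ vanishes at $a$, has Lipschitz constant at most $1$, and
is locally constant on $\Omega_{j,n}$. Outside $D$ it is at least
$\delta_{j,n}$. There are two possibilities:
\medskip

(I) $\limsup_{j\to\infty}\delta_{j,n}>0$ for some $n$;
\smallskip

(II) $\lim_{j\to\infty}\delta_{j,n}=0$ for every $n$.
\medskip

In each case we construct $t$-bounded measures, with $t$ independent of $j$,
and apply Lemma \ref{limit}. In Case I the measures are absolutely continuous
with respect to area and live outside $\Omega_{j,n}$. There we can divide by
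$G_j$, and the last term in \eqref{res} is cancelled exactly. In Case II the
measures live on curves inside $\Omega_{j,n}$, and this term is small.

\section{Case I: cutting off the zeros}\label{case1}

Fix $n$ and $\delta>0$ such that $\delta_{j,n}\ge3\delta$ for infinitely many
$j$. Only these $j$ will be considered. Note that $3\delta\le r$. The constants
$C_1$, $C_2$ below may depend on $n$, $\delta$, $r$, $K$, $A$, $B$, but not on
$j$ or on the parameter $\vep$ introduced in Step 2.
\smallskip

{\it Step 1. The cut-off function.} Let $\theta$ be the function which equals
$1$ on $[0,\delta]$, equals $0$ on $[2\delta,\infty)$, and is affine in
between. Put $f_j=\theta\circ\psi_{j,n}$. Then $f_j=1$ on $D(a,\delta)$,
$f_j=0$ outside $D$, and $f_j$ is Lipschitz with $|\dbar f_j|\le1/\delta$
almost everywhere. Moreover, $\dbar f_j=0$ almost everywhere outside the set
$$
Z_j=\overline D\setminus\big(D(a,\delta)\cup\Omega_{j,n}\cup\Lambda_j\big).
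$$
On $Z_j$ the matrix $G_j(z)$ is invertible and $\|G_j(z)^{-1}\|\le n$.
\smallskip

{\it Step 2. The initial vectors.} Let $0<\vep\le\delta/4$, to be chosen later,
and put $\Pi=P(D(a,\vep))$. The range of $\Pi^*$ is infinite-dimensional, and
$A^*$ is compact. Hence there exists $y_0=\Pi^*y_0$ with $\|y_0\|=1$ and
$\|A^*y_0\|\le\vep$. Choose $x'\in X$ with $\|x'\|\le2$ and
$\langle x',y_0\rangle=1$, and put $x_0=\Pi x'$. Then $\|x_0\|\le2K$ and
$\langle x_0,y_0\rangle=1$.

Let $j>1/\vep$. If $P_\zeta\Pi\ne0$, then $|\zeta-a|\le2\vep\le\delta/2$.
Therefore $f_j(S_j)\Pi=\Pi$, where $g(S_j)$ stands for $\sum g(\zeta)P_\zeta$.
Also, for $z\in Z_j$,
$$
\|R_j(z)\Pi\|\le\frac{2K}{\delta},\qquad
\Big\|R_j(z)\Pi-\frac{\Pi}{a-z}\Big\|\le\frac{4K\vep}{\delta^2}.
$$
It follows that
\begin{equation}\label{init}
\|BR_j(z)x_0\|\le C_1,\qquad \|A^*R_j(z)^*y_0\|\le C_1\vep,\qquad z\in Z_j .
\end{equation}

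{\it Step 3. Division by the generating function.} Define measures on $Z_j$ by
$$
\begin{aligned}
d\omega(z)&=-\frac1\pi\,\dbar f_j(z)\,G_j(z)^{-1}Q_jBR_j(z)x_0\,dm(z),\\
d\omega^*(z)&=-\frac1\pi\,\dbar f_j(z)\,(G_j(z)^*)^{-1}Q_jA^*R_j(z)^*y_0\,dm(z).
\end{aligned}
$$
By \eqref{init}, their densities are bounded uniformly in $j$. Since
$\int_D|\zeta-z|^{-1}dm(z)\le2\pi r$ for every $\zeta$, both measures are
$t$-bounded with $t$ independent of $j$. For $w\notin\overline D$ let
$f_{j,w}(z)=f_j(z)/(z-w)$, and put
$$
x_j=x_0+x[\omega],\qquad x_j(w)=f_{j,w}(S_j)x_0+x[\omega_w].
$$
The function $f_{j,w}$ is Lipschitz and compactly supported, and
$\dbar f_{j,w}(z)=\dbar f_j(z)/(z-w)$. By the Cauchy--Pompeiu formula applied
at the points of $\Lambda_j$,
$$
f_{j,w}(S_j)=\frac1\pi\int\dbar f_{j,w}(z)\,R_j(z)\,dm(z).
$$
Hence $\int G_j\,d\omega_w=-Q_jBf_{j,w}(S_j)x_0$. On the other hand,
$$
(T_j-w)f_{j,w}(S_j)x_0=x_0+AQ_jBf_{j,w}(S_j)x_0 .
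$$
Adding this to \eqref{res}, we obtain
$$
(T_j-w)x_j(w)=x_j,\qquad w\notin\overline D .
$$
The same computation shows that
$$
y_j=y_0+y[\omega^*],\qquad y_j(w)=f_{j,w}(S_j)^*y_0+y[\omega^*_w]
$$
satisfy $(T_j^*-w)y_j(w)=y_j$ for $w\notin\overline D$.
\smallskip

{\it Step 4. Passing to the limit.} We have
$$
\langle x[\omega],y_0\rangle=\langle x_0,y[\omega^*]\rangle
=-\frac1\pi\int_{Z_j}\dbar f_j\,
\big\langle G_j^{-1}Q_jBR_jx_0,\ A^*R_j^*y_0\big\rangle\,dm .
$$
By \eqref{init}, the modulus of this number is at most $C_2\vep$. Now fix
$\vep$ so that $C_2\vep\le1/2$. Then
$$
|\langle x_j,y_0\rangle|\ge\frac12,\qquad |\langle x_0,y_j\rangle|\ge\frac12 .
$$
The operators $f_{j,w}(S_j)\Pi$ have norms at most $K/\dist(w,\overline D)$. As
$j\to\infty$, they converge in norm to $\int_{D(a,\vep)}(z-w)^{-1}dP(z)$.
Together with Lemma \ref{vect}, this gives the boundedness and the weak
compactness required in Lemma \ref{limit}. We conclude that
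$X_T(\overline D)\ne\{0\}$ and $X^*_{T^*}(\overline D)\ne\{0\}$. \qed

\section{Case II: averaging over approximate zeros}\label{case2}

\subsection{Measures with bounded Cauchy transform}

The following lemma is a vector-valued version of the duality argument of
\cite{do}. It is essential that the bound does not depend on the vector field
$e$, on the dimension, or on the distance to the poles.

\begin{lemma}\label{dual}
Let $\eta$ be a finite measure satisfying \eqref{weak}. Let $Z$ be a Borel set
with $\eta(Z)>0$ and $\dist(Z,\Lambda_j)>0$, and let $e:Z\to E_j$ be a Borel
function with $\|e(z)\|\le1$. Then there is a Borel function $h:Z\to[0,1]$ such
that
$$
\int_Zh\,d\eta\ge\frac{\eta(Z)}2,\qquad
\max_{\zeta\in\Lambda_j}\Big\|\int_Z\frac{h(z)e(z)}{\zeta-z}\,d\eta(z)\Big\|\le2C_q .
$$
The same is true with $E_j^*$ in place of $E_j$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the set of functions $h:Z\to[0,1]$ with
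$\int h\,d\eta\ge\eta(Z)/2$. It is convex and weak$^*$ compact in
$L^\infty(\eta)$. Denote the second integral in the statement by
$\Phi_h(\zeta)$. The functions $\Phi_h$, $h\in\mathcal H$, form a convex
compact subset of the finite-dimensional space $\ell^\infty(\Lambda_j;E_j)$.

Suppose that this subset does not meet the closed ball of radius $2C_q$. By the
Hahn--Banach theorem, there exist $g_\zeta\in E_j^*$ with $\sum\|g_\zeta\|=1$
such that, for all $h\in\mathcal H$,
$$
2C_q<\rea\sum_{\zeta\in\Lambda_j}\langle\Phi_h(\zeta),g_\zeta\rangle
=\rea\int_Zh\,\langle e,g\rangle\,d\eta,
\qquad g(z)=\sum_{\zeta\in\Lambda_j}\frac{g_\zeta}{\zeta-z}.
$$
Let $h$ be the indicator of the set $\{z\in Z:\|g(z)\|\le2C_q/\eta(Z)\}$. By
\eqref{weak}, $h\in\mathcal H$. For this $h$ the last integral has modulus at
most $2C_q$, a contradiction. The proof for $E_j^*$ is identical.
\end{proof}

\subsection{Construction of the vectors}

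Assume (II). Put $M=cr$, where $c$ is the constant from Theorem A, and fix
$L\ge1$ such that
\begin{equation}\label{L}
4C_q\vep_L\le M/4 .
\end{equation}
Let $n\ge\max(4,L,4/M)$.
\smallskip

{\it Step 1. A measure on the approximate zeros.} Choose $j=j(n)\ge n$ with
$\delta_{j,n}<1/n$. There is a polygonal path $\Gamma$ from $a$ to $\partial D$
whose length outside $\Omega_{j,n}$ is less than $1/n$. Stopping it at its
first point on $\partial D$, we may assume that $\Gamma\subset\overline D$.
Since $\diam\Gamma\ge r$, Lemma \ref{curve} gives a measure $\eta$ on $\Gamma$
of mass $M$. By \eqref{growth}, $\eta$ is dominated by the one-dimensional
Hausdorff measure. Hence
$$
\eta(\Gamma\cap\Omega_{j,n})\ge M-1/n\ge 3M/4 .
$$

{\it Step 2. Reduction to finitely many coordinates.} Consider the inequalities
\begin{equation}\label{tight}
\|(I-Q_L)(G_j(z)-I)\|\le\frac14,\qquad\|(G_j(z)-I)(I-Q_L)\|\le\frac14
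\end{equation}
for the operator norms in $E_j$. By \eqref{gen}, Lemma \ref{fact}(b), and
\eqref{weak} with $Y=\M$, the set where at least one of them fails has
$\eta$-measure at most $4C_q\vep_L$. In view of \eqref{L}, there is a compact
set $Z_0\subset\Gamma\cap\Omega_{j,n}$ with $\eta(Z_0)\ge M/4$ on which
\eqref{tight} holds. It is disjoint from $\Lambda_j$.

By the definition of $\Omega_{j,n}$ and by compactness, there is a Borel
function $e:Z_0\to E_j$ with finitely many values such that
$$
\|e(z)\|=1,\qquad \|G_j(z)e(z)\|<1/n,\qquad z\in Z_0 .
$$
Write $e=G_je-(G_j-I)e$. The first inequality in \eqref{tight} gives
$\|(I-Q_L)e(z)\|\le1/n+1/4\le1/2$. So at each point of $Z_0$ one of the first
$L$ coordinates of $e(z)$ has modulus at least $1/(2L)$. Multiplying $e(z)$ by
a unimodular factor, we find an index $i=i(n)\le L$ and a Borel set
$Z\subset Z_0$ such that
\begin{equation}\label{coord}
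\eta(Z)\ge\frac M{4L},\qquad e_i(z)\ge\frac1{2L},\quad z\in Z .
\end{equation}
Passing to a subsequence, we assume that $i$ does not depend on $n$.
\smallskip

{\it Step 3. The average.} Let $h$ be given by Lemma \ref{dual}, and put
$d\omega=he\,d\eta$ on $Z$. This measure is $t$-bounded with
$t=\max(M,2C_q)$, which does not depend on $n$. Put
$$
x_n=x[\omega],\qquad x_n(w)=x[\omega_w],\quad w\notin\overline D .
$$
By Lemma \ref{vect}, the functions $x_n(\cdot)$ are holomorphic and uniformly
bounded on compact sets, and condition (a) of Lemma \ref{limit} holds. By
\eqref{res},
$$
\|(T_{j(n)}-w)x_n(w)-x_n\|\le\frac{\|A\|\,M}{n\dist(w,\overline D)}\to0,
\qquad n\to\infty,
$$
which is condition (b). Finally, by \eqref{gen},
$$
Q_jBx_n=\int_Z\big(G_j(z)e(z)-e(z)\big)h(z)\,d\eta(z).
$$
The $i$-th coordinate of the left-hand side is $\langle x_n,v_i\rangle$. Using
\eqref{coord} and the bound $\int h\,d\eta\ge M/(8L)$, we get
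$$
\rea\langle x_n,v_i\rangle\le\frac Mn-\frac M{16L^2}.
$$
Thus condition (c) holds as well, and $X_T(\overline D)\ne\{0\}$.
\smallskip

{\it Step 4. The adjoint operator.} We use the same sets $Z_0$. Since $G_j^*$
and $G_j$ have the same approximate zeros, there is a Borel function
$e^*:Z_0\to E_j^*$ with $\|e^*(z)\|=1$ and $\|G_j(z)^*e^*(z)\|<1/n$. The second
inequality in \eqref{tight} says that $\|(I-Q_L)(G_j(z)^*-I)\|\le1/4$. Hence
Step 2 applies to $e^*$, and yields an index $i^*\le L$ and a set $Z^*$
satisfying the analogue of \eqref{coord}. Lemma \ref{dual} gives a function
$h^*$ such that the measure $d\omega^*=h^*e^*\,d\eta$ on $Z^*$ is $t$-bounded.
For $y_n=y[\omega^*]$ and $y_n(w)=y[\omega^*_w]$ we obtain, as in Step 3,
$$
\|(T_{j(n)}^*-w)y_n(w)-y_n\|\le\frac{\|B\|\,M}{n\dist(w,\overline D)},\qquad
\rea\langle u_{i^*},y_n\rangle\le\frac Mn-\frac M{16L^2}.
$$
By Lemmas \ref{vect} and \ref{limit}, $X^*_{T^*}(\overline D)\ne\{0\}$. This
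completes the proof of Theorem \ref{loc}. \qed

\section{Proof of Theorem \ref{main}}\label{final}

Suppose that $\sigma_e(S)$ contains two distinct points. Take discs $D_1$ and
$D_2$ centered at these points and having disjoint closures. By Theorem
\ref{loc}, $X_T(\overline{D_1})\ne\{0\}$ and
$X^*_{T^*}(\overline{D_2})\ne\{0\}$. Lemma \ref{orth} gives a nontrivial
hyperinvariant subspace.

Now suppose that $\sigma_e(S)\subset\{\lambda\}$. For every $\vep>0$ the
compact set $\sigma(S)\setminus D(\lambda,\vep)$ is covered by finitely many
discs whose spectral projections have finite rank. So $S-\lambda$ is within
distance $K\vep$ of a finite rank operator. Thus $S-\lambda$ is compact, and so
is $T-\lambda$. If $T\ne\lambda I$ and $\dim X=\infty$, then $T$ has a
nontrivial hyperinvariant subspace by Lomonosov's theorem \cite{lo}. If
$\dim X<\infty$ and $T$ is not a multiple of the identity, we take an
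eigenspace. \qed

\begin{remark}
{\rm Theorem \ref{loc} does not say that the restriction of $T$ to the closure
of $X_T(\overline D)$ has small spectrum, and this may be false. Replace one
weight of the bilateral shift by zero. The result is a rank one perturbation of
a unitary operator, equal to the direct sum of the forward and the backward
unilateral shifts. Its generating function vanishes in the whole unit disc. For
any small disc $D$ centered on the unit circle, $X_T(\overline D)$ is dense in
the space of the backward shift.}
\end{remark}

\begin{remark}
{\rm Our argument does not cover all nuclear perturbations in $L^1$ or in a
general Banach space, and we do not claim that the exponent $1/2$ in (i) is the
best possible. Theorems \ref{main} and \ref{loc} hold, with the same proofs,
for every scalar type operator $S$ and every perturbation $V$ which admits a
factorization as in Lemma \ref{fact}.}
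\end{remark}

\end{document}
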